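\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hd}{\hat d}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\cost}{cost}

\title{Convexity properties of manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental group of a compact orientable $3$-manifold is almost convex with respect to some finite generating set if and only if no prime summand is a closed {\em Sol} manifold. This extends the classification of Shapiro and Stein beyond the geometric case. We use the same obstruction to find a nilpotent group, and fundamental groups of finite volume manifolds of pinched negative curvature, which have no almost convex generating set.
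\end{abstract}

\maketitle

\section{Introduction}

Balls in a Cayley graph are rarely convex, but in many groups two nearby points of a ball can be joined by a short detour inside it. Let $G$ be a group with finite generating set $X$. The pair $(G,X)$ is {\em almost convex} if for each $k$ there is an $N$ such that, for all $n$, any two points of the ball $B(n)$ at distance at most $k$ are joined by a path in $B(n)$ of length at most $N$. The definition is due to J. Cannon \cite{C}, who showed that it suffices to check $k=2$, and that hyperbolic groups have this property. By work of C. Thiel \cite{T} the choice of $X$ matters, so the basic question about a group is whether it has any almost convex generating set.

This question has been studied for $3$-manifold groups from the start. Cannon, W. Floyd, M. Grayson and W. Thurston \cite{CFGT} showed that the answer is no for closed {\em Sol} manifolds. M. Shapiro and M. Stein \cite{SS} completed the proof that it is yes for closed manifolds with any of the other seven geometries. It is also yes for geometrically finite hyperbolic manifolds, by results of W. Neumann and Shapiro \cite{NS} on the falsification by fellow traveler property, which implies almost convexity \cite{E}. Y. Antol\'in and L. Ciobanu \cite{AC} extended these results to groups hyperbolic relative to suitable subgroups.

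Geometrization does not reduce the general case to these, since almost convexity can be lost in gluing along a torus. For example, some {\em Sol} groups are amalgams of two Klein bottle groups over $\Z^2$. To our knowledge the question has remained open for graph manifolds, and for manifolds with both Seifert and hyperbolic pieces. We prove:

\medskip
{\bf Theorem \ref{thm:main}} Let $M$ be a compact connected orientable $3$-manifold, possibly with boundary. Then $\pi_1(M)$ is almost convex with respect to some finite generating set if and only if no prime summand of $M$ is a closed {\em Sol} manifold.
\medskip

For a non-geometric irreducible manifold the generating set is easy to describe. Start with any finite generating set, and add the first $R$ powers of the Seifert fibers and of finitely many further curves on the decomposing and boundary tori, with $R$ large. We make no claim about other generating sets, or about nonorientable manifolds.

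Our starting point is an idea of M. Horak, Stein and J. Taback \cite{HST}. They carry a failure of convexity from one word metric on Thompson's group $F$ to another along a coarse isometry, that is, a map which changes distances by a bounded additive amount. The error is absorbed by first retreating a fixed distance toward the center of the ball. We use this in two ways. To construct paths in a ball, we retreat and then rearrange geodesics at bounded cost. To rule out paths, we use the coarse isometric embedding of a peripheral subgroup in a relatively hyperbolic group.

The second argument also applies in higher dimensions. Fundamental groups of closed negatively curved manifolds are almost convex with respect to every generating set, and B. Farb \cite{F2} records Cannon's conjecture that this extends to manifolds of finite volume. In variable curvature the conjecture fails, even if one may choose the generating set.

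\medskip
{\bf Theorem \ref{thm:cusp}} In every dimension at least $5$ there is a complete Riemannian manifold of finite volume, with sectional curvature between two negative constants, whose fundamental group is not almost convex with respect to any finite generating set.
\medskip

The cusp is built from the Engel group $\Z^3\rtimes\Z$, which has no almost convex generating set by Theorem \ref{thm:engel}. We know of no earlier example of polynomial growth. In contrast, M. Duchin and Shapiro \cite{DS} prove that the Heisenberg group is almost convex with respect to every generating set.

Several other ideas are borrowed. Interchanging two commuting excursions is the method of \cite{CFGT}, developed further in \cite{MS,W}. Adding many central generators goes back to \cite{SS}. Enlarging a generating set until geodesics become relative quasi-geodesics is a technique of \cite{AC}. Our condition (T2) is modeled on Farb's bounded coset penetration \cite{F1}, and related fiber coordinates for graph manifolds appear in \cite{HRSS}.

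\section{Estimating word length in $3$-manifold groups}\label{sec:length}

In this section we isolate four properties of $3$-manifold groups, and use them to choose a generating set whose geodesics we can control. We use standard facts about hyperbolic graphs, including stability of quasi-geodesics and their local-to-global principle \cite{BH,CDP}.

Let $G$ be a group with finite symmetric generating set $Y$. A {\em system of axes} is a $G$-set with finitely many orbits, together with an infinite cyclic subgroup $T_\alpha$ fixing $\alpha$ for each of its elements $\alpha$, such that $T_{g\alpha}=gT_\alpha g^{-1}$. Choose orbit representatives $\alpha_1,\dots,\alpha_r$ and generators $f_i$ of $T_{\alpha_i}$. The {\em carrier} of $\alpha\in G\alpha_i$ is
$$Z_\alpha=\{g\in G \mid g\alpha_i=\alpha\}.$$
If $\tau$ is the $k$th power of a generator of $T_\alpha$, we write $\|\tau\|=|k|$.

Form a graph $\hG$ from the Cayley graph $\Gamma(G,Y)$ by adding an edge from $g$ to $\tau g$ for every $\alpha$, every $g\in Z_\alpha$ and every nontrivial $\tau\in T_\alpha$. We call this edge a {\em twist} with {\em axis} $\alpha$, {\em value} $\tau$ and {\em size} $\|\tau\|$. Its reverse has value $\tau^{-1}$. Since $\tau g=gf_i^k$ with $|k|=\|\tau\|$, we label it by $f_i^k$. Let $\hd$ be the metric of $\hG$. The {\em net twist} $t_\alpha(\gamma)\in T_\alpha$ of a path $\gamma$ is the product of the values of its twists with axis $\alpha$.

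\begin{defn}
A system of axes is {\em tame} if the following hold.
\begin{enumerate}
\item[(T1)] The graph $\hG$ is hyperbolic.
\item[(T2)] For each $N$ there is a bound on $\|t_\alpha(\gamma)\|$ over all axes $\alpha$ and all closed paths $\gamma$ with at most $N$ edges.
\item[(T3)] There is an $L$ such that every path in $\hG$ from a vertex $g$ to a carrier $Z_\alpha$ has a vertex $h$ with $d_Y(h,Z_\alpha)\le L$ and $\hd(g,h)\le\hd(g,Z_\alpha)+L$.
\item[(T4)] For $\alpha\neq\beta$ and any $E$, the $E$-neighborhoods of $Z_\alpha$ and $Z_\beta$ in $\hG$ have bounded intersection.
\end{enumerate}
\end{defn}

We will often {\em slide} a twist along a path. Suppose that a twist with axis $\alpha$ and value $\tau$ is followed, later in the path, by a vertex $h\in Z_\alpha$. Delete the twist, translate the subpath between it and $h$ by $\tau^{-1}$, and insert the twist from $\tau^{-1}h$ to $h$. The endpoints of the path do not change. In this way two twists with the same axis can be made consecutive and then merged, which lowers the number of edges. Call a path {\em reduced} if its twists have distinct axes. Geodesics of $\hG$ are therefore reduced.

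\begin{theorem}\label{thm:tame}
Let $M$ be a compact orientable irreducible $3$-manifold containing an incompressible torus, possibly in its boundary. Suppose that $M$ is neither a closed geometric manifold nor an $I$-bundle over the torus or Klein bottle. Then $G=\pi_1(M)$ has a tame system of axes.
\end{theorem}

\begin{proof}
We first recall the consequences of the torus decomposition and of Thurston's hyperbolization theorem; see \cite{AFW,K}. Take the JSJ tori and the boundary tori of $M$, and replace each torus bounding a twisted $I$-bundle over the Klein bottle by the core Klein bottle. The lifts of these surfaces to the universal cover are planes, called {\em walls}. They cut the universal cover into {\em chambers}, arranged as a tree. The stabilizer of a wall $W$ has a side-preserving subgroup $H_W\cong\Z^2$ of index at most two. The stabilizer $G_V$ of a chamber $V$ is of one of two kinds.
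\begin{enumerate}
\item If $V$ is {\em hyperbolic}, then $G_V$ is hyperbolic relative to the groups $H_W$ of its walls, taken up to conjugacy.
\item If $V$ is {\em Seifert}, the regular fiber generates an infinite cyclic normal subgroup $T_V$ of $G_V$ which lies in each of these $H_W$. The quotient $G_V/T_V$ is hyperbolic relative to the groups $H_W/T_V$.
\end{enumerate}
If two Seifert chambers share a wall, their fiber subgroups meet trivially. Otherwise the fibration would extend across the torus or Klein bottle, contrary to minimality of the decomposition.

Each Seifert chamber $V$ will be an axis, with group $T_V$, and we regard it as an axis of each of its walls. To a wall $W$ with fewer than two axes we give new ones, belonging to $W$ alone, so that it has two axes whose groups are independent in $H_W$. This can be done equivariantly. Indeed, over a Klein bottle either both adjacent chambers are Seifert or neither is, and in the latter case we take the two eigendirections of the involution of $H_W$.

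Triangulate $M$ with the chosen surfaces as subcomplexes, and let $\Delta_0$ be the $1$-skeleton of the universal cover. Form $\Delta$ by adding a twist from $v$ to $\tau v$ whenever $v$ is a vertex of a wall, $\alpha$ is an axis of that wall, and $1\neq\tau\in T_\alpha$. Twists slide in $\Delta$ as they do in $\hG$. Write $\Delta_V$ and $\Delta_W$ for the subgraphs belonging to a closed chamber and to a wall. The graphs $\Delta_W$ have uniformly bounded diameter.

Fix a vertex $v_0$. Since $G$ has finitely many orbits of pairs $(v,\alpha)$ as above, $Z_\alpha v_0$ is at uniformly bounded Hausdorff distance in $\Delta_0$ from the union of the walls with axis $\alpha$. Hence $g\mapsto gv_0$ is a quasi-isometry $\hG\to\Delta$. Extend it to paths as follows. A $Y$-edge goes to a bounded path in $\Delta_0$. A twist goes to a twist with the same axis and value, preceded and followed by bounded paths in $\Delta_0$. This preserves net twists.

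{\em Proof of (T1).} Each $\Delta_V$ is quasi-isometric to the relative Cayley graph of $G_V$ or of $G_V/T_V$, so these graphs are uniformly hyperbolic. Collapsing each $\Delta_W$ to a point is a quasi-isometry of $\Delta$. The resulting graph consists of uniformly hyperbolic graphs glued at cut vertices in the pattern of a tree, and so it is hyperbolic.

{\em Proof of (T2).} A closed path in $\Delta$ which does not lie in one chamber has a subpath which leaves a wall $W$, stays in one chamber, and returns to $W$. Cut this off using a bounded path in $\Delta_W$, and repeat. Each step lowers the number of edges outside walls. Since net twists are additive, it suffices to consider a closed path $\gamma$ with boundedly many edges in a single $\Delta_V$.

We use the following fact \cite[Lemma 2.27]{Os}. In the relative Cayley graph of a relatively hyperbolic group, suppose that a closed path with $N$ edges has exactly one peripheral edge in a given coset. Then the label of that edge has word length bounded in terms of $N$.

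Suppose that $V$ is hyperbolic, and let $W$ be a wall of $V$ with axes $\alpha$ and $\beta$. No other wall of $V$ has either axis. Slide the twists lying in $W$ until they are consecutive. As $H_W$ is abelian and fixes both axes, this changes neither $t_\alpha(\gamma)$ nor $t_\beta(\gamma)$. The fact above bounds the length of the product $t_\alpha(\gamma)t_\beta(\gamma)$ in $H_W$, and independence bounds both factors.

Suppose that $V$ is Seifert. The same argument in the quotient by $T_V$ bounds $t_\beta(\gamma)$ for every axis $\beta\ne V$. To bound $t_V(\gamma)$, slide and merge twists until $\gamma$ is reduced. This does not change $t_V(\gamma)$, because each translation used lies in some $H_W$ and so centralizes $T_V$. All twists of the new path with axis other than $V$ have bounded size, by the case just proved. The twist with axis $V$, if there is one, therefore joins points at bounded distance in $\Delta_0$, and its size is bounded too.

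{\em Proof of (T3) and (T4).} If $\alpha$ is not a Seifert chamber, then $Z_\alpha$ has uniformly bounded diameter in $\hG$. In that case (T4) is clear, and (T3) holds with $h$ the last vertex of the path.

Now let $\alpha$ be a Seifert chamber $V$. If $gv_0\in V$, take $h=g$. Otherwise some wall $W$ of $V$ separates $gv_0$ from $V$. Every path from $g$ to $Z_V$ then has a vertex whose image is uniformly close to $W$ in $\Delta_0$. Let $h$ be such a vertex on the given path, and $h'$ such a vertex on a shortest path. Both $d_Y(h,Z_V)$ and $\hd(h,h')$ are uniformly bounded, which gives (T3). Finally, two distinct Seifert chambers are separated by a wall $W$. A vertex within $E$ of both carriers maps to within bounded distance of the bounded graph $\Delta_W$, which gives (T4).
\end{proof}

For the rest of this section let $G$ be any group with a tame system of axes. For an integer $R\geq1$ put
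$$X_R=Y\cup\{f_i^k \mid 1\le i\le r,\ 0<|k|\le R\}.$$
Give each $Y$-edge of $\hG$ {\em cost} $1$, and each twist of size $k$ cost $\lceil k/R\rceil$. Distance in $\Gamma(G,X_R)$ is the least cost of a path in $\hG$. We regard a path in $\hG$ also as a path in $\Gamma(G,X_R)$, whose length is its cost, by writing each twist as a string of letters $f_i^{\pm R}$ followed by a remainder.

Call a path {\em taut} if it has least cost among paths with its endpoints and, subject to this, fewest edges. Subpaths of taut paths are taut. Taut paths are reduced, since merging twists does not raise the cost.

In a hyperbolic graph, a closed path with $N$ edges can be contracted by cutting off at most $N$ closed paths of uniformly bounded length. So (T1) and (T2) give a constant $C$ such that
\begin{equation}\label{eq:linear}
\|t_\alpha(\gamma)\|\le CN\quad\text{for every closed path $\gamma$ with $N$ edges.}
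\end{equation}

\begin{lemma}\label{lem:compare}
Let $\gamma$ be a path in $\hG$ with $n$ edges, and let $\sigma$ be a geodesic of $\hG$ with the same endpoints and $D$ edges. Let $u$ be the number of edges of $\gamma$ which are not twists about an axis occurring in $\sigma$. Then
$$\cost(\sigma)\le\cost(\gamma)-u+D+\frac{2CDn}{R}.$$
\end{lemma}

\begin{proof}
The path $\sigma$ is reduced and $D\le n$. By \eqref{eq:linear}, the size of a twist of $\sigma$ is at most $2Cn$ plus the total size of the twists of $\gamma$ with the same axis. A twist of size $k$ has cost between $k/R$ and $1+k/R$. Sum over the edges of $\sigma$, and note that each of the $u$ unused edges of $\gamma$ costs at least $1$.
\end{proof}

\begin{lemma}\label{lem:qg}
There are constants $R_0$ and $\lambda$ such that, for all $R\ge R_0$, taut paths are $(\lambda,\lambda)$-quasi-geodesics in $\hG$.
\end{lemma}

\begin{proof}
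By the local-to-global principle, there are $N_0$ and $\lambda$ with the following property. A path is a $(\lambda,\lambda)$-quasi-geodesic provided that each subpath with $n\le N_0$ edges has endpoints at a distance $D$ with $n\le 2D+1$. Let $R\ge R_0=2CN_0^2$, and apply Lemma \ref{lem:compare} to a subpath of a taut path with $n\le N_0$ edges. It is reduced, so $u\ge n-D$. It has least cost, so $u\le D+1$. Thus $n\le 2D+1$.
\end{proof}

\section{Coarse isometries and convexity}\label{sec:coarse}

The restriction of a word metric to a subgroup is usually not a word metric, so we need notions which tolerate an additive error. Call a left-invariant metric $d$ on a group $P$ {\em admissible} if its balls are finite and there is a constant $c$ such that any two points are joined by a sequence $p_0,\dots,p_n$ with
$$\bigl|\,d(p_i,p_j)-|i-j|\,\bigr|\le c\quad\text{for all } i,j.$$
We call such a sequence a {\em rough geodesic}. An admissible metric is bi-Lipschitz to a word metric. Write $|p|=d(1,p)$.

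\begin{defn}
An admissible metric is {\em coarsely almost convex} if there is a constant $c'$ such that for every $k$ there is an $N$ with the following property. Any $p,q$ with $d(p,q)\le k$ are joined by a sequence $p=p_0,\dots,p_N=q$ with $d(p_i,p_{i+1})\le c'$ and $|p_i|\le\max\{|p|,|q|\}+c'$.
\end{defn}

It is essential that $c'$ does not depend on $k$. The next theorem is our version of \cite[Theorem 3.1]{HST}, with a projection in place of the coarse inverse.

\begin{theorem}\label{thm:transfer}
Let $G$ be hyperbolic relative to a finite collection of subgroups, and let $P$ have finite index in one of them. For any finite generating set $X$ of $G$, the restriction of $d=d_X$ to $P$ is admissible. If $(G,X)$ is almost convex, this restriction is coarsely almost convex.
\end{theorem}

\begin{proof}
A geodesic from $g\in G$ to a point of a peripheral subgroup passes uniformly close to any nearest point to $g$ in that subgroup \cite{Si}. Since $P$ has finite index, there are therefore a map $\pi:G\to P$, equal to the identity on $P$, and a constant $c$ such that
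\begin{equation}\label{eq:gate}
d(g,p)\ge d(g,\pi g)+d(\pi g,p)-c\qquad(g\in G,\ p\in P).
\end{equation}
If $g$ lies on a geodesic between $p,q\in P$, adding \eqref{eq:gate} for $p$ and for $q$ gives $d(g,\pi g)\le c$. So $\pi$ takes this geodesic to a rough geodesic in $P$.

Adding \eqref{eq:gate} for the pairs $(g,\pi h)$ and $(h,\pi g)$ gives $d(\pi g,\pi h)\le d(g,h)+c$. In particular $|\pi g|\le|g|+c$. Applying $\pi$ to the paths provided by almost convexity gives the required sequences, with $c'=c+1$.
\end{proof}

We now give an obstruction which applies to all admissible metrics at once. Let $\chi:P\to\Z$ be an epimorphism with abelian kernel $A$. Let $F:A\to\mathbb R$ be a function such that $\sup_{g\in A}|F(ga)-F(g)|<\infty$ for each $a\in A$. For real $n\geq 1$ put
$$m(n)=\min\{|g| \mid g\in A,\ F(g)\ge n\}.$$

\begin{lemma}\label{lem:oneside}
Suppose that $m(n)=O(\sqrt n)$ and that $d$ is coarsely almost convex. Then there are $n_j\to\infty$, elements $g_j$ realizing $m(n_j)$, and rough geodesics from $1$ to $g_j$, such that
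\begin{enumerate}
\item $m(n_j)/\sqrt{n_j}$ tends to $\liminf_{n\to\infty} m(n)/\sqrt n$, and
\item on these rough geodesics $\chi$ is uniformly bounded below, or uniformly bounded above.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $m$ is nondecreasing, and $[n-n^{3/4},n]$ contains $\lfloor n^{5/8}\rfloor$ intervals of length $n^{1/8}$ with disjoint interiors. So for large $n$ it contains a point $n'$ with $m(n')-m(n'-n^{1/8})\le1$. Apply this to a sequence realizing the lower limit. We obtain $n_j$ satisfying (1) such that, for any $g_j$ realizing $m(n_j)$,
\begin{equation}\label{eq:min}
\text{each } a\in A \text{ satisfies } |g_ja|\ge|g_j|-1 \text{ for all large } j.
\end{equation}
Choose rough geodesics from $1$ to $g_j$. If no subsequence satisfies (2), then the maximum of $\chi$ on them tends to $+\infty$ and the minimum to $-\infty$. We show that this is impossible. Below, the terms $O(1)$ are independent of $j$ and $k$.

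Take a maximal subpath on which $\chi>0$ and which contains the maximum. Its length tends to infinity, and its ends are within $O(1)$ of points $a_1,a_2\in A$. Translate it by $g_ja_2^{-1}\in A$, which preserves $\chi$. The translate ends near $g_j$. Since $A$ is abelian, it begins near $a_1(a_2^{-1}g_j)$, an element of length at most $|g_j|-d(a_1,a_2)+O(1)$. Fix $k$, and let $p_j$ be the point $k$ steps before the end of the translate. Then
$$\chi(p_j)>0,\qquad d(p_j,g_j)\le k+O(1),\qquad |p_j|\le|g_j|-k+O(1).$$
The minimum of $\chi$ gives a point $q_j$ with the same bounds and $\chi(q_j)<0$.

Join $p_j$ to $q_j$ using coarse almost convexity. As $\chi$ changes sign, some point of the joining sequence is within $O(1)$ of $A$. This gives $a\in A$ with $|g_ja|\le|g_j|-k+O(1)$, where $a$ lies in a finite set depending only on $k$. For large $k$ this contradicts \eqref{eq:min}.
\end{proof}

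\subsection{Application to {\em Sol} summands}

\begin{corollary}\label{cor:sol}
If a finitely generated group $G$ has the fundamental group of a closed Sol manifold as a free factor, then $G$ is not almost convex with respect to any finite generating set.
\end{corollary}

\begin{proof}
A free product is hyperbolic relative to its factors. The {\em Sol} factor has a finite index subgroup $P=A\rtimes\langle t\rangle$, where $A=\Z^2$ and $t$ acts with eigenvalues $\mu>1$ and $\mu^{-1}$. By Theorem \ref{thm:transfer}, it suffices to show that no admissible metric on $P$ is coarsely almost convex.

Let $\chi$ be the exponent of $t$, let $u$ and $s$ be the expanding and contracting coordinates on $A$, and put $F=\min\{|u|,|s|\}$. For nontrivial $a\in A$, the elements $t^iat^{-2i}at^i$ show that $m(n)=O(\log n)$. If $\chi$ is uniformly bounded above on a rough geodesic from $1$ to $g\in A$, then $|u(g)|=O(|g|)$. If it is uniformly bounded below, then $|s(g)|=O(|g|)$. So Lemma \ref{lem:oneside} would give $n_j=O(\log n_j)$, which is false.
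\end{proof}

\subsection{Application to negatively curved manifolds}

The {\em Engel group} is
$$\EE=\bigl(\Z[t^{\pm1}]/(t-1)^3\bigr)\rtimes\langle t\rangle.$$
It is torsion-free nilpotent of class three, and is generated by $t$ and the element $a$ corresponding to the polynomial $1$. A word in $t$ and $a$ traces a lattice path from the origin in the $(x,y)$-plane, with steps $(1,0)$ for $t$ and $(0,1)$ for $a$. If the path ends on the line $x=0$, the element it represents is determined by its final $y$-coordinate and the integrals
$$\phi_1=\int x\,dy,\qquad\phi_2=\int x^2\,dy.$$
These are homomorphisms on the abelian subgroup $\{x=0\}$. The central element $z=(t-1)^2$ has $\phi_1=0$ and $\phi_2=2$. It lies in the third term of the lower central series, so $z^i$ has word length $O(|i|^{1/3})$.

\begin{theorem}\label{thm:engel}
For $e\ge0$, no admissible metric on $P=\EE\times\Z^e$ is coarsely almost convex. In particular, $P$ is not almost convex with respect to any finite generating set.
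\end{theorem}

\begin{proof}
Let $\chi$ be the $x$-coordinate of the image in $\EE$, and put $F=\phi_1-|\phi_2|$ on its kernel. We have $\phi_1(g)=O(|g|^2)$, while $F(t^ia^it^{-2i}a^{-i}t^i)=2i^2$. So $\liminf m(n)/\sqrt n$ is finite and positive.

Suppose that the metric is coarsely almost convex, and apply Lemma \ref{lem:oneside}. The automorphism inverting $t$ and $a$ preserves $F$ and negates $\chi$, so we may assume that $\chi$ is bounded below. Write $n=n_j$, $g=g_j$ and $\ell=m(n)$, so that $\ell^2$ is comparable to $n$. We will show that for large $j$,
\begin{equation}\label{eq:better}
m(4.7\,n)\le 2.1\,\ell.
\end{equation}
Since $2.1<\sqrt{4.7}$, this contradicts part (1) of the lemma.

Joining consecutive points of the rough geodesic by bounded words gives a lattice path $\gamma$ of length $O(\ell)$. Let $k$ be the maximum of $\chi$ on the rough geodesic. From $n\le\phi_1(g)\le O(\ell)(k+O(1))$ we see that $k$ is comparable to $\ell$. Put
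$$f(x)=x-\frac{6x^2}{5k}.$$
As $|\phi_2(g)|\le\phi_1(g)=O(n)$, we have $\int_\gamma f(x)\,dy\ge n-O(\ell)$.

Fix a large integer $q$. In what follows the implied constants do not depend on $q$, and $n$ is large compared to $q$. Cut the rough geodesic into $q$ pieces of length $O(\ell/q)$, with the $i_0$th piece ending where $\chi=k$. This gives $g=h_1\cdots h_q$ with $\sum|h_i|\le\ell+O(q)$. Let $v_i$ be the displacement of $h_i$ in the plane, and let $\Pi$ be the polygonal path with sides $v_1,\dots,v_q$. Each piece forms a loop of length $O(\ell/q)$ with its chord, and $f$ varies by $O(\ell/q)$ on this loop. Hence
$$\int_\Pi f(x)\,dy\ge n-O(n/q).$$
On $\Pi$ we have $-O(1)\le x\le k$, and so $|f|\le 5k/24$. The vector
$$w=\frac12\Bigl(\sum_{i\le i_0}v_i-\sum_{i>i_0}v_i\Bigr)$$
has the form $(k,k')$, and $\int_\Pi f(x)\,dx=0$. Therefore
$$\int_\Pi f\,dy=\frac1k\int_\Pi f\,(k\,dy-k'dx)\le\frac5{24}\sum_l|\det(w,v_l)|\le\frac5{24}\,S,$$
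where $S=\sum_{i<l}|\det(v_i,v_l)|$. Thus $S\ge4.8\,n-O(n/q)$.

The number $S$ is the area of the centrally symmetric convex polygon $\sum_i[0,v_i]$, whose boundary consists of the $2q$ vectors $\pm v_i$ in counterclockwise order. Concatenate the pieces $h_i^{\pm1}$ in this order. Then permute cyclically, splitting one piece, so as to start at a point whose $x$-coordinate is within $O(1)$ of that of the center of the polygon. We obtain an element $h$ with $\chi(h)=0$ and $|h|\le2\ell+O(q)$.

With this starting point as origin, the boundary of the polygon has $\int x\,dy=S$ and $\int x^2dy=O(S)$. Comparing each piece with its chord again, we find that
$$\phi_1(h)\ge4.8\,n-O(n/q),\qquad|\phi_2(h)|=O(\ell^3/q).$$
Multiplying $h$ by a power of $z$ of length $O(\ell/q^{1/3})$ makes $|\phi_2|\le1$ and leaves $\phi_1$ unchanged. For large $q$ this proves \eqref{eq:better}.
\end{proof}

\begin{theorem}\label{thm:cusp}
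In every dimension at least $5$ there is a complete Riemannian manifold of finite volume, with sectional curvature between two negative constants, whose fundamental group is not almost convex with respect to any finite generating set.
\end{theorem}

\begin{proof}
Let $Q$ be the nilmanifold of dimension $4+e$ with fundamental group $\EE\times\Z^e$. It is a principal circle bundle, so it bounds a disc bundle. P. Ontaneda \cite{On} proves that an almost flat manifold which bounds smoothly is the cusp cross-section of a complete, finite volume manifold $M$ of pinched negative curvature with one cusp. The group $\pi_1(M)$ is hyperbolic relative to its cusp subgroup $\pi_1(Q)$ \cite{Bo,F1}. Now apply Theorems \ref{thm:transfer} and \ref{thm:engel}.
\end{proof}

\section{Convexity results}

In this section we show that the generating sets of Section \ref{sec:length} are almost convex, and then deduce the classification for $3$-manifolds. We first prove:

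\begin{theorem}\label{thm:ac}
If $G$ has a tame system of axes, then $(G,X_R)$ is almost convex for all sufficiently large $R$.
\end{theorem}

\begin{proof}
Let $R_0$ and $\lambda$ be as in Lemma \ref{lem:qg}. There is a constant $K$ such that, if two $(\lambda,\lambda)$-quasi-geodesic rays in $\hG$ are at finite Hausdorff distance, then each eventually lies in the $K$-neighborhood of the other. Fix $R\ge\max\{R_0,4CK\}$ and write $d=d_{X_R}$.

Suppose that $(G,X_R)$ is not almost convex. After translating and passing to a subsequence, there are points $x,y$ with $d(x,y)\le2$, and balls containing them with centers $z_j$, such that no path of length at most $j$ joins $x$ to $y$ in the $j$th ball. In particular $d(x,z_j)\to\infty$. Fix a nonprincipal ultrafilter. All limits in $j$ are taken along it, and all statements involving $j$ are meant for almost every $j$. The function
$$b(g)=\lim_j\bigl(d(g,z_j)-d(x,z_j)\bigr)$$
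is integer valued and $1$-Lipschitz. It suffices to join $x$ to $y$ by a path on which $b\le\max\{b(x),b(y)\}$, since this path lies in the $j$th ball.

Consider sequences in $G$ with bounded steps along which $b\to-\infty$. Call two of them {\em equivalent} if, for every $n$, their tails lie in the same component of the subgraph of $\Gamma(G,X_R)$ spanned by $\{b\le-n\}$. This is an equivalence relation, and sequences at finite Hausdorff distance are equivalent. We will find equivalent rays from $x$ and $y$ along which $b$ decreases. As in \cite{HST}, the retreat along these rays absorbs every bounded additive error.

\medskip
{\em Step 1: Descents.} Let $\gamma=(\gamma_j)$ be a sequence of taut paths from a fixed vertex, with costs tending to infinity. In $\Gamma(G,X_R)$ they converge to a ray $r_\gamma$. Write $g_m$ for the vertex of $\gamma_j$ reached after $m$ edges of $\hG$, and $c_m$ for the cost of these edges. Both depend on $j$. For fixed $m$, the $m$th edge, if it exists, either has constant label or is a twist whose size tends to infinity. In the second case we call it {\em long}.

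If no edge is long, the $\gamma_j$ converge to an infinite taut path in $\hG$. Otherwise the first long edge has a fixed initial vertex and a fixed axis $\alpha$. Its value is $\tau^{s_j}$, where $\tau$ is a fixed generator of $T_\alpha$ and $s_j\to\infty$. We then say that $\gamma$ has {\em type} $(\alpha,\tau)$. In this case $r_\gamma$ is at finite Hausdorff distance from the {\em $\tau$-ray} $1,\tau,\tau^2,\dots$.

We call $\gamma$ a {\em descent} if there is an $E$ such that, for each fixed $m$,
\begin{equation}\label{eq:descent}
c_m+d(g_m,z_j)\le d(x,z_j)+E.
\end{equation}
Then $b(r_\gamma(t))\le E-t$. Choose taut paths $\gamma_j$ from $x$ to $z_j$ and $\gamma'_j$ from $y$ to $z_j$. These are descents, and $b$ decreases at every step of their rays. It remains to prove that these two rays are equivalent.

\medskip
{\em Step 2: Moving a twist past a path.} We claim the following. Let $\eta$ be any sequence of taut paths as in Step 1, with vertices $g_m$ and costs $c_m$. Let $\tau$ generate $T_\alpha$, let $s_j\to\infty$, and fix $E$. Call $m$ {\em good} if
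$$d(g_m,Z_\alpha)\le E\quad\text{and}\quad c_m+s_j/R+d(\tau^{s_j}g_m,z_j)\le d(x,z_j)+E.$$
{\em If infinitely many $m$ are good, or if a long edge precedes $g_m$ for some good $m$, then $r=r_\eta$ is equivalent to the $\tau$-ray.}

For good $m$ and fixed $s\ge0$, a detour to $Z_\alpha$ gives
\begin{equation}\label{eq:detour}
d(\tau^sg_m,\tau^{s_j}g_m)\le 2E+1+(s_j-s)/R.
\end{equation}
Under either hypothesis, each point $r(t)$ comes before $g_m$ for some good $m$. Traveling from $\tau^sr(t)$ to $\tau^sg_m$, then to $\tau^{s_j}g_m$, and then to $z_j$, we find that
\begin{equation}\label{eq:quadrant}
b(\tau^sr(t))\le 3E+1-s/R-t\qquad(s,t\ge0).
\end{equation}

Next we find $l\ge1$ such that $d(r(t),\tau^lr(t))$ is bounded on an infinite set of $t$. If no edge is long, then $r$ comes within $E$ of $Z_\alpha$ infinitely often, and $l=1$ works.

Otherwise let $\beta$ be the axis of the first long edge, and choose a good $m$ beyond it. Extend the first $m$ edges of $\eta_j$ at both ends, by boundedly many $Y$-edges, to a reduced path $p_j$ with ends in $Z_\alpha$. For fixed $i\geq1$, the paths $p_j$ and $\tau^ip_j$ form a closed path together with two twists of size $i$. The path $\tau^ip_j$ has exactly one twist with axis $\tau^i\beta$, and its size tends to infinity. By (T2), $p_j$ also has a twist with axis $\tau^i\beta$. Since $p_j$ has boundedly many edges, there are only finitely many axes $\tau^i\beta$. So a positive power of $\tau$ fixes $\beta$, and its square $\tau^l$ centralizes $T_\beta$. The tail of $r$ lies in one $T_\beta$-orbit, so $d(r(t),\tau^lr(t))$ is eventually constant.

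Now take a large $t$ in this infinite set, and a large multiple $s$ of $l$. Follow $\tau^sr$ from $\tau^sr(0)$ to $\tau^sr(t)$, and then pass through $\tau^{s-l}r(t),\tau^{s-2l}r(t),\dots,r(t)$. The steps are bounded independently of $s$ and $t$. By \eqref{eq:quadrant}, the maximum of $b$ along the way tends to $-\infty$ as $s,t\to\infty$. This proves the claim.

\medskip
{\em Step 3: Removing a persistent twist.} The paths $\gamma_j$ and $\gamma_j'$ are uniform quasi-geodesics in $\hG$ with nearby endpoints. If one has boundedly many edges, so does the other, and we go directly to Step 4. Otherwise they {\em fellow travel}: there is an $E_1$ such that, for each fixed $m$, the $m$th vertex of either is within $\hd$-distance $E_1$ of the other path.

Call an axis $\alpha$ {\em persistent} if $\lim_j\hd(g_m,Z_\alpha)$ is bounded independently of $m$. Descents which fellow travel have the same persistent axes, and by (T4) there is at most one.

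Suppose that $\gamma$ has type $(\alpha,\tau)$ with $\alpha$ persistent. Let $\eta_j$ be the part of $\gamma_j$ after its first long edge, translated by $\tau^{-s_j}$. These are taut paths from a fixed vertex of $Z_\alpha$. They have no twist with axis $\alpha$, because $\gamma_j$ is reduced.

Apply (T3) to the subpath of $\gamma_j$ from $g_m$ back to the end of the long edge. It gives a vertex within $d_Y$-distance $L$ of $Z_\alpha$. By persistence and Lemma \ref{lem:qg}, the index of this vertex differs from $m$ by a bounded amount. So infinitely many vertices of $\gamma$ are within $L$ of $Z_\alpha$. As $Z_\alpha$ is $T_\alpha$-invariant, the same holds for the corresponding vertices of $\eta$. By \eqref{eq:descent} for $\gamma$, their indices are good for $\eta$, with a single constant $E$.

Step 2 now shows that $r_\eta$ is equivalent to the $\tau$-ray, and hence to $r_\gamma$. Inequality \eqref{eq:detour} with $s=0$ gives \eqref{eq:descent} for $\eta$ at its good indices, and so at all indices by the triangle inequality. Thus $\eta$ is a descent. At good indices, corresponding vertices of $\eta$ and $\gamma$ are within $\hd$-distance $2L+1$. By stability of quasi-geodesics, $\eta$ fellow travels $\gamma$.

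Replace $\gamma$ by $\eta$, and treat $\gamma'$ in the same way. We may thus assume that $\gamma$ and $\gamma'$ are fellow traveling descents, and that neither has a type whose axis is persistent.

\medskip
{\em Step 4: One of the descents has a long edge.} Say $\gamma$ has type $(\alpha,\tau)$. We find a closed path with boundedly many edges, made of
\begin{enumerate}
\item an initial segment of $\gamma_j$ containing its first long edge,
\item a path $\sigma_j$ with no twist about $\alpha$,
\item an initial segment of $\gamma'_j$, reversed, and
\item a fixed path of $Y$-edges.
\end{enumerate}
If $\gamma_j$ and $\gamma_j'$ have boundedly many edges, use all of both, with $\sigma_j$ trivial. Otherwise $\alpha$ is not persistent, so there is an $m$ beyond the long edge with $\hd(g_m,Z_\alpha)>E_1$. Take for $\sigma_j$ a path with at most $E_1$ edges from $g_m$ to $\gamma_j'$.

Both $\gamma_j$ and $\gamma'_j$ are reduced. By (T2), $\gamma'_j$ has a twist with axis $\alpha$ and value $\tau^{s'_j}$, where $s'_j\to\infty$, starting at a vertex of fixed index $m'$. If this is its first long edge, then $\gamma'$ also has type $(\alpha,\tau)$. If not, \eqref{eq:descent} at the index $m'+1$ shows that $m'$ is good for $\gamma'$ and the sequence $s_j'$, and Step 2 applies. In both cases $r_{\gamma'}$ is equivalent to the $\tau$-ray, and hence to $r_\gamma$.

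\medskip
{\em Step 5: Neither descent has a long edge.} The descents now converge to infinite taut paths at finite Hausdorff distance in $\hG$. Choose a vertex $g$ far along the first, and a vertex $g'$ of the second with $\hd(g,g')\le K$. Let $\eta$ be the path which runs from $g$ back along the first, across a fixed path of $Y$-edges, and out along the second to $g'$. Let $n$ be its number of edges. Each axis occurs at most twice in $\eta$, so Lemma \ref{lem:compare} applies with $D\le K$ and $u\ge n-2K$. As $R\ge4CK$, it gives
$$d(g,g')\le\cost(\eta)-n/2+3K.$$
By \eqref{eq:descent} we have $b(g)+b(g')\le-\cost(\eta)+O(1)$. So every point $h$ on a geodesic from $g$ to $g'$ in $\Gamma(G,X_R)$ satisfies
$$2b(h)\le b(g)+b(g')+d(g,g')\le-n/2+O(1).$$
Letting $n\to\infty$ shows that the two rays are equivalent.

In every case the rays from $x$ and $y$ are joined within $\{b\le\max\{b(x),b(y)\}\}$, which is the desired contradiction.
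\end{proof}

Combining Theorem \ref{thm:ac} with the obstruction of Section \ref{sec:coarse}, we obtain:

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected orientable $3$-manifold, possibly with boundary. Then $\pi_1(M)$ is almost convex with respect to some finite generating set if and only if no prime summand of $M$ is a closed Sol manifold.
\end{theorem}

\begin{proof}
If $M$ has a {\em Sol} summand, apply Corollary \ref{cor:sol}. Suppose that it has none. After capping boundary spheres, $\pi_1(M)$ is a free product of infinite cyclic groups and the groups of the irreducible summands.

A free product of almost convex groups is almost convex with respect to the union of their generating sets. Indeed, if $x,y\in B(n)$ have a common neighbor $w\notin B(n)$, then both lie in the coset of the factor containing the last syllable of $w$, and almost convexity of that factor applies. So we may assume that $M$ is irreducible.

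If $M$ is closed and geometric, its geometry is not {\em Sol}, and the result is the theorem of Shapiro and Stein \cite{SS}. If $M$ is an $I$-bundle over the torus or Klein bottle, then $\pi_1(M)$ has the square grid as a Cayley graph, and this is almost convex. If $M$ contains no incompressible torus and is not closed and geometric, then $\pi_1(M)$ is hyperbolic by geometrization, and so is almost convex \cite{C}. In all other cases $\pi_1(M)$ has a tame system of axes by Theorem \ref{thm:tame}, and Theorem \ref{thm:ac} applies.
\end{proof}

\begin{thebibliography}{CFGT}

\bibitem[AC]{AC} Y. Antol\'in and L. Ciobanu, {\em Finite generating sets of relatively hyperbolic groups and applications to geodesic languages}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, {\em $3$-manifold groups}, European Mathematical Society, 2015.

\bibitem[Bo]{Bo} B. Bowditch, {\em Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).

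\bibitem[BH]{BH} M. Bridson and A. Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[C]{C} J. Cannon, {\em Almost convex groups}, Geom. Dedicata 22 (1987), 197--210.

\bibitem[CFGT]{CFGT} J. Cannon, W. Floyd, M. Grayson and W. Thurston, {\em Solvgroups are not almost convex}, Geom. Dedicata 31 (1989).

\bibitem[CDP]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, {\em G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[DS]{DS} M. Duchin and M. Shapiro, {\em The Heisenberg group is pan-rational}, Adv. Math. 346 (2019).

\bibitem[E]{E} M. Elder, {\em Finiteness and the falsification by fellow traveler property}, Geom. Dedicata 95 (2002), 103--113.

\bibitem[F1]{F1} B. Farb, {\em Relatively hyperbolic groups}, Geom. Funct. Anal. 8 (1998).

\bibitem[F2]{F2} B. Farb, {\em Some problems on mapping class groups and moduli space}, Proc. Sympos. Pure Math. 74 (2006), 11--55.

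\bibitem[HRSS]{HRSS} M. Hagen, J. Russell, A. Sisto and D. Spriano, {\em Equivariant hierarchically hyperbolic structures for $3$-manifold groups via quasimorphisms}, arXiv preprint, 2022.

\bibitem[HST]{HST} M. Horak, M. Stein and J. Taback, {\em Convexity properties of Thompson's group $F$}, arXiv:0801.1862.

\bibitem[K]{K} M. Kapovich, {\em Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.

\bibitem[MS]{MS} C. Miller and M. Shapiro, {\em Solvable Baumslag--Solitar groups are not almost convex}, Geom. Dedicata 72 (1998).

\bibitem[NS]{NS} W. Neumann and M. Shapiro, {\em Automatic structures, rational growth, and geometrically finite hyperbolic groups}, Invent. Math. 120 (1995), 259--287.

\bibitem[On]{On} P. Ontaneda, {\em Riemannian hyperbolization}, Publ. Math. IH\'ES 131 (2020).

\bibitem[Os]{Os} D. Osin, {\em Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

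\bibitem[SS]{SS} M. Shapiro and M. Stein, {\em Almost convex groups and the eight geometries}, Geom. Dedicata 55 (1995), 125--140.

\bibitem[Si]{Si} A. Sisto, {\em Projections and relative hyperbolicity}, Enseign. Math. 59 (2013).

\bibitem[T]{T} C. Thiel, {\em Zur Fast-Konvexit\"at einiger nilpotenter Gruppen}, dissertation, Bonn, 1991.

\bibitem[W]{W} A. Warshall, {\em Strongly $t$-logarithmic $t$-generating sets: geometric properties of some soluble groups}, arXiv:0808.2789.

\end{thebibliography}

\end{document}
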